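\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[left=30mm,right=30mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{cvn}[equation]{Convention}
\newtheorem{question}[equation]{Question}
\newtheorem{definition}[equation]{Definition}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\nn}{\mathcal{N}}
\newcommand{\am}{\mathcal{M}}
\newcommand{\zz}{\mathcal{Z}}
\newcommand{\ov}[1]{\overline{#1}}

\title[Amenable automatic groups]{Amenable automatic groups are virtually abelian}
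\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every amenable automatic group is virtually abelian. In particular, this confirms the conjecture that soluble automatic groups are virtually abelian. The proof rests on a local-to-global principle for bounded combings recognised by an automaton: if the combing lines do not branch in a single ball of a fixed radius, then the group has an element of infinite order with finite conjugacy class. In an appendix we show that an infinite amenable asynchronously automatic group has an infinite cyclic subgroup whose commensurator has finite index.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{automatic group} is, informally, a finitely generated group with a normal form that a finite automaton can recognise and that moves by a bounded amount when the group element does. The class was introduced in \cite{ECHLPT}, and it is one of the standard models for non-positive curvature in group theory. A hallmark of non-positive curvature is that amenability forces flatness. For instance, an amenable group acting geometrically on a CAT(0) space is virtually abelian \cite{AdamsBallmann}.

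For automatic groups, even the soluble case of this principle has been an open problem since the early days of the theory. The conjecture that a soluble automatic group is virtually abelian is usually attributed to Thurston; see \cite{GrovesHermiller,Rees} for discussions. It is known for nilpotent groups \cite{ECHLPT}, for polycyclic groups \cite{Harkins}, and under the stronger hypothesis of biautomaticity \cite{Romankov}. All these results use the algebraic structure of soluble groups, which has no counterpart for general amenable groups.

In this paper we work only with F\o lner sets and with the geometry of the combing.

\subsection{Main results}

Our main theorem is the following.

\begin{theorem}\label{thmi:main}
Every amenable automatic group is virtually abelian.
\end{theorem}

\begin{corollary}\label{cori:soluble}
Every soluble, or more generally elementary amenable, automatic group is virtually abelian.
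\end{corollary}

The proof of Theorem~\ref{thmi:main} has three parts: a local-to-global principle (Theorem~\ref{thmi:global}), a count showing that amenable groups satisfy its local hypothesis (Lemma~\ref{lem:folner}), and a construction of combings on central quotients (Theorem~\ref{thm:quotient}). To make an induction possible, we work with \emph{regular partial combings} (Definition~\ref{def:combing}). These behave like automatic structures, except that they only have to reach, coarsely, a collection of arbitrarily large balls.

The words of a combing form a rooted tree that is mapped to the group. After discarding its finite branches, we call a ball of the group \emph{unbranched} if the tree coarsely fills it and has neither its root nor a branch point there (Definition~\ref{def:unbranched}). In such a ball the combing lines are periodic, and boundedness forces neighbouring lines to have the same period. This local picture determines an algebraic property of the whole group.

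\begin{theorem}[Globalization of parallel lines]\label{thmi:global}
Let $G$ be a group with a pruned regular partial combing. There is a scale $R_0$ such that, if one ball of radius $R_0$ is unbranched, then $G$ contains an element of infinite order whose centraliser has finite index.
\end{theorem}

Theorem~\ref{thmi:global} does not assume amenability, and $R_0$ is explicit in the constants of the combing. Its conclusion is the best one can expect in this generality: in $F_2\times\langle z\rangle$, the normal forms $wz^k$, with $w$ reduced, have arbitrarily large unbranched balls.

If $G$ is amenable, there is no room for the tree to branch everywhere, so Theorem~\ref{thmi:global} produces a virtually central element $z$. We then cut the combing lines at the moment when they start running in the direction of $z$. The result is a regular partial combing of $C_G(z)/\langle z\rangle$ with a simpler automaton. Induction gives the following strengthening of Theorem~\ref{thmi:main}.

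\begin{theorem}\label{thmi:partial}
An amenable group with a regular partial combing is virtually abelian.
\end{theorem}

Two consequences are worth recording. Firstly, if Thompson's group $F$ is automatic, then it is not amenable. Secondly, amenability can be read off from the automaton.

\begin{corollary}\label{cori:decidable}
There is an algorithm that, given an automatic structure for a group, decides whether the group is amenable.
\end{corollary}

Synchronous fellow travelling is needed in Theorem~\ref{thmi:main}, because the soluble group $BS(1,2)$ is asynchronously automatic \cite[Section~7.4]{ECHLPT}. Part of the argument survives in that setting, as we show in Appendix~\ref{sec:async}.

\begin{theorem}\label{thmi:async}
Every infinite amenable asynchronously automatic group contains an infinite cyclic subgroup whose commensurator has finite index.
\end{theorem}

Regularity of the language is used throughout, and our methods leave the following question open.

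\begin{question}
Is every amenable group with a bounded quasi-geodesic combing virtually abelian?
\end{question}

\subsection{Earlier work and related methods}

The nilpotent case of Corollary~\ref{cori:soluble} is \cite[Theorem~8.2.8]{ECHLPT}. Gersten and Short proved that polycyclic subgroups of biautomatic groups are virtually abelian \cite[Theorem~6.15]{GerstenShort}. Groves and Hermiller isolated a class of nilpotent-by-abelian groups that is relevant to the conjecture and ruled out its nilpotent-by-cyclic members \cite{GrovesHermiller}. Harkins treated polycyclic automatic groups \cite{Harkins}, Roman'kov treated soluble biautomatic groups \cite{Romankov}, and Valiunas treated soluble subgroups of Helly groups \cite{Valiunas}. To our knowledge, Theorem~\ref{thmi:main} is new even for biautomatic groups. Its proof uses none of these results. Unlike \cite{GerstenShort} and \cite{Valiunas}, it says nothing about arbitrary subgroups.

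The strategy has parallels in the work of Dru\c{t}u, Spriano and Zbinden on weakly Morse quasi-geodesics \cite{DSZ}. They use a bounded combing to turn a condition at one fixed scale into a global statement, by moving the endpoint of a combing line in small steps and showing that the line cannot jump \cite[Lemma~3.1]{DSZ}. They also cut combing lines at \emph{exit points}, and they compare two lines by flowing up along them and then crossing from one to the other \cite[Section~4]{DSZ}. In their work these devices control negatively curved directions. Here we deal with flat ones: the first device has an analogue in the proof of Theorem~\ref{thmi:global}, and the other two in that of Theorem~\ref{thm:quotient}.

Some other ingredients have well-known precedents. Gilman used loops of an automaton to find elements of infinite order \cite{Gilman}. The pigeonhole argument on word differences in Lemma~\ref{lem:adjacent} is standard in the subject, see for instance \cite{GerstenShort}. The count of branch points in Lemma~\ref{lem:folner} is the Burton--Keane argument from percolation theory \cite{BurtonKeane}. Finally, Mosher proved that central quotients of biautomatic groups are biautomatic \cite{Mosher}. Theorem~\ref{thm:quotient} is a substitute for his theorem that requires only one-sided fellow travelling, at the cost of producing only a partial combing.

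\section{Preliminaries}

\begin{cvn}
All groups are finitely generated and carry a left-invariant word metric $d$, defined by a finite symmetric generating set. We write $|g|=d(1,g)$. Balls $B(x,R)$ and neighbourhoods $\nn_R(Y)$ are closed, radii are integers, and $b(R)$ is the cardinality of a ball of radius $R$.
\end{cvn}

A subset $Y\subseteq G$ is \emph{$r$--large} if $\nn_r(Y)$ contains balls of arbitrarily large radius, and \emph{large} if it is $r$--large for some $r$. Quasi-isometries send large sets to large sets.

We use amenability through F\o lner's criterion: if $G$ is amenable, then for all $R\geq 0$ and $\epsilon>0$ there is a non-empty finite set $\Phi\subseteq G$ with $|\nn_R(\Phi)\setminus\Phi|\leq\epsilon|\Phi|$. Subgroups and quotients of amenable groups are amenable.

\subsection{Automata}

An \emph{automaton} $\am$ over a finite alphabet $A$ is a finite directed graph with a base vertex and with edges labelled by $A$. Its vertices are called \emph{states}. We require that distinct edges leaving the same state have distinct labels, and that every state can be reached from the base state. The \emph{language} of $\am$ is the set $L$ of labels of directed paths starting at the base state. It is closed under taking prefixes. The \emph{state of} a word $u\in L$ is the endpoint of the corresponding path.

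A strongly connected component of $\am$ is \emph{cyclic} if it contains a directed cycle, possibly of length one. The \emph{depth} of $\am$ is the largest number of cyclic components visited by a single directed path. If the depth is $0$, then $L$ is finite.

\begin{notation}
We write $\ell(u)$ for the length of a word $u$, and $u(t)$ for its prefix of length $\min\{t,\ell(u)\}$. Given a map from $A$ to a group $G$, we write $\ov{u}$ for the element represented by $u$, and we say that $u$ \emph{ends at} $\ov u$. For a set of words $W$ we put $\ov W=\{\ov u : u\in W\}$. We always choose the generating set of $G$ so that $|\ov a|\leq 1$ for all $a\in A$.
\end{notation}

\subsection{Combings}

\begin{definition}[Regular partial combing]\label{def:combing}
A \emph{regular partial combing} of $G$ consists of an automaton $\am$ over an alphabet $A$ and a map $A\to G$, such that the language $L$ of $\am$ has the following properties.
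\begin{enumerate}[label=\textup{(C\arabic*)}]
\item\label{C1} There is $N$ such that at most $N$ words of $L$ end at any given element of $G$.
\item\label{C2} For every $D$ there is $K(D)$ such that, if $u,v\in L$ and $d(\ov u,\ov v)\leq D$, then $d(\ov{u(t)},\ov{v(t)})\leq K(D)$ for all $t\geq0$.
\item\label{C3} The set $\ov L$ is $r$--large for some $r$.
\end{enumerate}
The combing is \emph{pruned} if every state of $\am$ has an outgoing edge. Its \emph{depth} is the depth of $\am$.
\end{definition}

These conditions do not depend on the word metric. Whenever a combing is fixed, the symbols $L$, $N$, $K(\cdot)$ and $r$ have the above meaning, and $n$ is the number of states.

We need only the following fact about automatic groups \cite[Theorems~2.3.5 and~2.5.1]{ECHLPT}. If $G$ is automatic, there are a regular language $L_0$ over a finite generating set, mapping bijectively onto $G$, and a constant $K_0$, such that $d(\ov{u(t)},\ov{v(t)})\leq K_0$ for all $t$ whenever $u,v\in L_0$ and $d(\ov u,\ov v)\leq1$.

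\begin{lemma}[Automatic structures give partial combings]\label{lem:automatic}
The set $L$ of prefixes of words of $L_0$ is the language of a regular partial combing of $G$, and $\ov L=G$.
\end{lemma}
\begin{proof}
Take a deterministic automaton accepting $L_0$, and delete the states that lie on no accepted path. What remains is an automaton in our sense, with language $L$; let $n$ be its number of states. Every $u\in L$ extends to a word $u^+\in L_0$ by at most $n$ letters. The word $u$ is determined by $\ov{u^+}\in B(\ov u,n)$ and by the number of added letters, so \ref{C1} holds with $N=(n+1)b(n)$. We have $d(\ov{u(t)},\ov{u^+(t)})\leq n$ for all $t$, so \ref{C2} holds with $K(D)=K_0(D+2n)+2n$. Finally, $\ov L\supseteq\ov{L_0}=G$.
\end{proof}

\begin{lemma}[Nearby words have similar lengths]\label{lem:length}
In a regular partial combing, if $u,v\in L$ and $d(\ov u,\ov v)\leq D$, then $|\ell(u)-\ell(v)|\leq N\,b(K(D))$.
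\end{lemma}
\begin{proof}
Suppose that $\ell(u)\leq\ell(v)$. The words $v(t)$ with $\ell(u)\leq t\leq\ell(v)$ are distinct, and by \ref{C2} they end in $B(\ov u,K(D))$. The bound follows from \ref{C1}.
\end{proof}

\begin{lemma}[Pruning]\label{lem:prune}
If an infinite group has a regular partial combing, then it has a pruned one of no greater depth.
\end{lemma}
\begin{proof}
Delete all states from which no cycle can be reached. By \ref{C3} the language $L$ is infinite, so the base state survives. Every surviving state can be reached through surviving states and has an edge to a surviving state. The depth does not increase, and \ref{C1} and \ref{C2} pass to the new language.

If $u\in L$ has length at least $n$, then two of its last $n+1$ prefixes have the same state, so the prefix $u(\ell(u)-n)$ survives. If $u$ is shorter, it ends within distance $n$ of the endpoint of the empty word. Hence the image of the new language is $(r+n)$--large.
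\end{proof}

\subsection{Terminal words and their directions}\label{sec:terminal}

Fix a regular partial combing and a positive multiple $M$ of $n!$.

\begin{definition}[Fork, terminal word, direction]
A word of $L$ is a \emph{fork} if its state has at least two outgoing edges. A state is \emph{terminal} if it lies on a directed cycle all of whose states have exactly one outgoing edge. A word of $L$ is \emph{terminal} if its state is.

For a terminal state $q$, let $c_q$ be the unique word of length $M$ that can be read from $q$. The \emph{direction} of a terminal word $u$ with state $q$ is the element
\[
\tau(u)=\ov u\,\ov{c_q}\,\ov u^{\,-1}\in G.
\]
For $z\in G$, we denote by $L_z$ the set of terminal words with direction $z$.
\end{definition}

Since $n!$ divides $M$, reading $c_q$ from $q$ leads back to $q$.

\begin{lemma}[Basic properties of directions]\label{lem:direction}
Let $u\in L_z$ have state $q$.
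\begin{enumerate}
\item\label{dir:extend} Every word of $L$ that has $u$ as a prefix belongs to $L_z$.
\item\label{dir:flow} For every $k\geq0$, the word $uc_q^k$ belongs to $L$ and ends at $z^k\ov u$.
\item\label{dir:order} The element $z$ has infinite order.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $c_q=aw$ with $a$ a letter. The only extension of $u$ by one letter is $ua$. Its state $q'$ is terminal and $c_{q'}=wa$. Hence $\tau(ua)=\ov{ua}\;\ov{wa}\;\ov{ua}^{\,-1}=\ov u\;\ov{aw}\;\ov u^{\,-1}=z$, and \eqref{dir:extend} follows by induction. Item \eqref{dir:flow} is immediate from the definition. Item \eqref{dir:order} follows from \eqref{dir:flow} and \ref{C1}.
\end{proof}

\section{Globalization of parallel lines}\label{sec:global}

In this section we prove Theorem~\ref{thmi:global}. We fix a pruned regular partial combing of a group $G$.

\begin{definition}[Unbranched ball]\label{def:unbranched}
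A ball in $G$ is \emph{unbranched} if it is contained in $\nn_r(\ov L)$, it does not contain $1$, and no fork ends in it.
\end{definition}

\begin{lemma}[Long periodic tails]\label{lem:tail}
Let $B(x,R)$ be unbranched and let $n\leq j\leq R$. If $u\in L$ ends in $B(x,R-j)$, then $\ell(u)>j$, and $u(t)$ is terminal for all $t\geq\ell(u)-j+n$.
\end{lemma}
\begin{proof}
If $\ell(u)\leq j$, then $1\in B(x,R)$, which is excluded. The prefixes $u(t)$ with $t\geq\ell(u)-j$ end in $B(x,R)$, so their states have exactly one outgoing edge. Two of the first $n+1$ of these prefixes have the same state. The closed path between them consists of states with exactly one outgoing edge, so that state is terminal, and so are all the later ones.
\end{proof}

We now fix the constants for this section and the next:
\begin{equation}\label{eq:constants}
\begin{gathered}
K=K(2r+1),\qquad \Lambda=N\,b(K),\qquad P=n^2\,b(K),\\
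M=P!,\qquad m=n+P+\Lambda,\qquad R_0=m+r+n\,b(r).
\end{gathered}
\end{equation}
Directions are taken with respect to this $M$, which is a multiple of $n!$. The next lemma shows that the direction cannot jump when the endpoint of a word moves by a small amount.

\begin{lemma}[Neighbouring lines are parallel]\label{lem:adjacent}
Let $B(x,R)$ be unbranched, with $R\geq m$. If $u,v\in L$ end in $B(x,R-m)$ and $d(\ov u,\ov v)\leq 2r+1$, then $u$ and $v$ are terminal and $\tau(u)=\tau(v)$.
\end{lemma}
\begin{proof}
Let $T=\min\{\ell(u),\ell(v)\}$. By Lemma~\ref{lem:length}, $T\geq\max\{\ell(u),\ell(v)\}-\Lambda$. By Lemma~\ref{lem:tail} with $j=m$, we have $T>P$, and both $u(t)$ and $v(t)$ are terminal for all $t\geq T-P$.

To each of the $P+1$ integers $t\in[T-P,T]$ associate the triple
\[
\Bigl(\text{state of }u(t),\ \ \text{state of }v(t),\ \ \ov{u(t)}^{\,-1}\,\ov{v(t)}\Bigr).
\]
By \ref{C2}, the last entry lies in $B(1,K)$, so there are at most $P$ possible triples. Hence two times $t<t'$ give the same triple $(q,q',\delta)$. Write $u(t')=u(t)\alpha$ and $v(t')=v(t)\beta$. The words $\alpha$ and $\beta$ have the same length $p=t'-t\leq P$, and they label closed paths at $q$ and $q'$ respectively. The equality of the last entries reads $\ov\alpha^{\,-1}\delta\,\ov\beta=\delta$, that is,
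\begin{equation}\label{eq:sameperiod}
\ov{u(t)}\;\ov\alpha\;\ov{u(t)}^{\,-1}=\ov{v(t)}\;\ov\beta\;\ov{v(t)}^{\,-1}.
\end{equation}
Since $p$ divides $M$, we have $\alpha^{M/p}=c_q$ and $\beta^{M/p}=c_{q'}$. Raising \eqref{eq:sameperiod} to the power $M/p$ gives $\tau(u(t))=\tau(v(t))$. Lemma~\ref{lem:direction}\eqref{dir:extend} completes the proof.
\end{proof}

Consider the finite set
\begin{equation}\label{eq:Z}
\zz=\bigl\{e\,\ov{c_q}\,e^{-1}\ :\ e\in B(1,r),\ q\text{ a terminal state}\bigr\},\qquad |\zz|\leq n\,b(r).
\end{equation}
The following is a more precise form of Theorem~\ref{thmi:global}.

\begin{theorem}\label{thm:global}
Let $B(x,R)$ be an unbranched ball with $R\geq R_0$. Then there is an element $z$ of infinite order such that the conjugacy class of $z$ is contained in $\zz$, and $B(x,R-m-r)\subseteq\nn_r(\ov{L_z})$.
\end{theorem}
\begin{proof}
Let $R'=R-m-r$, so that $R'\geq|\zz|$. For each $y\in B(x,R')$ choose $u_y\in L$ with $d(\ov{u_y},y)\leq r$. All these words end in $B(x,R-m)$, so they are terminal. Put $z=\tau(u_x)$. This element has infinite order by Lemma~\ref{lem:direction}\eqref{dir:order}.

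Slide the endpoint along a geodesic from $x$ to a given $y\in B(x,R')$. The words associated to consecutive vertices end at distance at most $2r+1$, so they have the same direction by Lemma~\ref{lem:adjacent}. Hence $u_y\in L_z$ for all $y\in B(x,R')$, which proves the last assertion. Moreover, if $q$ is the state of $u_y$ and $e=y^{-1}\ov{u_y}$, then
\[
y^{-1}zy=e\,\ov{c_q}\,e^{-1}\in\zz .
\]

For $j\geq0$, let $C_j=\{y^{-1}zy : y\in B(x,j)\}$. We have shown that
\[
\emptyset\neq C_0\subseteq C_1\subseteq\dots\subseteq C_{|\zz|}\subseteq\zz ,
\]
so $C_j=C_{j+1}$ for some $j<|\zz|$. Then $C_j$ is invariant under conjugation by every generator. It is therefore the whole conjugacy class of $z$.
\end{proof}

\section{Amenability and unbranched balls}

We now show that amenable groups satisfy the hypothesis of Theorem~\ref{thm:global} at every scale. The first lemma does not use \ref{C2}.

\begin{lemma}[Amenable groups leave no room to branch]\label{lem:folner}
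Let $G$ be an infinite amenable group. Let $\am$ be an automaton in which every state has an outgoing edge, and whose language satisfies \ref{C1} and \ref{C3}. Then there are unbranched balls of every radius.
\end{lemma}
\begin{proof}
Fix $R$, and put $b=b(R)$ and $\epsilon=1/(3Nb)$. Choose a non-empty finite set $\Phi$ with
\[
|\nn_{R+1}(\Phi)\setminus\Phi|\leq\epsilon|\Phi|.
\]
As $G$ is infinite, the left-hand side is at least $1$, so $|\Phi|\geq 3b$. By \ref{C3}, after translating $\Phi$ on the left we may assume that $\Psi=\nn_R(\Phi)$ is contained in $\nn_r(\ov L)$.

Let $V$ be the set of words of $L$ that end in $\Psi$. It is finite by \ref{C1}. Let $f$ be the number of forks in $V$. Every word of $V$ has at least one extension by one letter in $L$, and every fork has at least two. All these extensions are distinct, so there are at least $|V|+f$ of them, and at least $f$ of them are not in $V$. Those that are not in $V$ end in $\nn_1(\Psi)\setminus\Psi\subseteq\nn_{R+1}(\Phi)\setminus\Phi$. By \ref{C1},
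\[
f\leq N\epsilon|\Phi|=\frac{|\Phi|}{3b}.
\]
The number of points of $\Phi$ within distance $R$ of $1$, or of the endpoint of a fork, is therefore at most $(f+1)b\leq\frac23|\Phi|$. If $x$ is any other point of $\Phi$, then $B(x,R)$ is unbranched.
\end{proof}

\begin{proposition}\label{prop:direction}
Let $G$ be an infinite amenable group with a pruned regular partial combing, and let $M$ be as in \eqref{eq:constants}. Then there is $z\in G$ with the following properties.
\begin{enumerate}
\item\label{z:fc} The element $z$ has infinite order and finite conjugacy class.
\item\label{z:large} The set $\ov{L_z}$ is $r$--large.
\item\label{z:undistorted} There are $\lambda,C>0$ such that $|z^k|\geq\lambda k-C$ for all $k\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:folner} and Theorem~\ref{thm:global}, for every $R\geq R_0$ there is $z_R\in\zz$ satisfying \eqref{z:fc} and such that $\nn_r(\ov{L_{z_R}})$ contains a ball of radius $R-m-r$. Since $\zz$ is finite, some element $z$ occurs for infinitely many $R$. It satisfies \eqref{z:fc} and \eqref{z:large}.

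To prove \eqref{z:undistorted}, fix $k\geq1$. Choose a ball $B(x,r+kM)\subseteq\nn_r(\ov{L_z})$ and a word $u\in L_z$ with $d(\ov u,x)\leq r$. Let $q$ be the state of $u$, so that $uc_q^k$ ends at $z^k\ov u$. The distance $s=d(\ov u,z^k\ov u)$ satisfies $1\leq s\leq kM$, so a geodesic between these two points stays in the chosen ball. Following it, we find words
\[
u=u_0,\ u_1,\ \dots,\ u_s=uc_q^k
\]
in $L$ such that consecutive ones end at distance at most $2r+1$. Lemma~\ref{lem:length} gives $kM\leq\Lambda s$.

By \eqref{z:fc}, there is a constant $C_0$ such that every conjugate of $z$ has the form $h^{-1}zh$ with $|h|\leq C_0$. Hence $s=|\ov u^{\,-1}z^k\ov u|\leq|z^k|+2C_0$. Thus $|z^k|\geq kM/\Lambda-2C_0$.
\end{proof}

\section{Combings and central quotients}

This section contains the inductive step, followed by the proofs of the main results.

\subsection{Cutting the combing lines}

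\begin{theorem}\label{thm:quotient}
Let $G$ be a group with a regular partial combing, given by an automaton $\am$, and let $M$ be a positive multiple of $n!$. Suppose that $z\in G$ has finite conjugacy class and that $\ov{L_z}$ is large. Then $H=C_G(z)/\langle z\rangle$ has a regular partial combing whose depth is strictly smaller than that of $\am$.
\end{theorem}
\begin{proof}
\textbf{Outline of the proof:} We keep only the combing lines that eventually run in the direction of $z$, and we cut each of them when it starts to do so. Two such lines may end close together in $H$ but far apart in $G$. In that case we flow up along one of them, in the direction of $z$, until the endpoints are close in $G$, and then we apply \ref{C2}. The flow stays in a bounded subset of $H$, so the original lines fellow travel in $H$. Cutting removes the last cyclic component from each path, which lowers the depth.

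\textbf{Setup:} Let $G_0=C_G(z)$, which has finite index in $G$, and let $Z=\langle z\rangle$. Choose a finite set $\Theta\ni1$ of representatives for the right cosets of $G_0$. Write each $g\in G$ as
\[
g=\rho(g)\,\theta(g),\qquad \rho(g)\in G_0,\quad\theta(g)\in\Theta .
\]
Define a pseudo-metric on $G$ and a surjection onto $H$ by
\[
d_Z(g,h)=\min_{k\in\Z}d(z^kg,h),\qquad \varphi(g)=\rho(g)Z .
\]
The map $\rho$ moves points by a bounded amount, and $G_0$ is undistorted in $G$. Hence $\varphi\colon(G,d_Z)\to H$ is a quasi-isometry.

We first record cosets in the automaton. Let $\am'$ have as states the pairs $(q,\theta)$, where $q$ is a state of $\am$ and $\theta\in\Theta$. For each edge $q\to q'$ of $\am$ labelled $a$, and each $\theta\in\Theta$, add an edge
\[
(q,\theta)\longrightarrow\bigl(q',\theta(\theta\ov a)\bigr)
\]
labelled by a new letter $(\theta,a)$, and let this letter represent $\varphi(\theta\ov a)\in H$. The base state is the pair formed by the base state of $\am$ and $1$. Discard the states that cannot be reached from it, and let $n'$ be the number of remaining states.

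Paths from the base state of $\am'$ correspond bijectively to words of $L$, and we identify the two. A word $u$ with state $q$ in $\am$ has state $(q,\theta(\ov u))$ in $\am'$. By telescoping, its new label represents $\varphi(\ov u)$. We continue to write $\ov u$ for the element of $G$.

Since $\rho(\ov u)$ commutes with $z$, a word $u$ with state $(q,\theta)$ belongs to $L_z$ if and only if $q$ is terminal and $\theta\,\ov{c_q}\,\theta^{-1}=z$. We call such states of $\am'$ \emph{good}. By Lemma~\ref{lem:direction}\eqref{dir:extend}, edges leaving a good state lead to good states. Moreover, every good state lies on a cycle of $\am'$: if $u\in L_z$ has state $(q,\theta)$, then $uc_q$ ends at $z\ov u$, so it has the same state.

An \emph{entry word} is a word of $L_z$ with no proper prefix in $L_z$. Every word of $L_z$ has exactly one entry word as a prefix. Let $L^\flat$ be the set of prefixes of entry words. It is the language of the automaton $\am^\flat$ obtained from $\am'$ by deleting the states from which no good state can be reached, as well as the edges leaving good states, and then discarding unreachable states. Every word of $L^\flat$ extends to an entry word by at most $n'$ letters. We show that $\am^\flat$ is the required combing of $H$.

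\begin{claim}\label{claim:depth}
The depth of $\am^\flat$ is smaller than the depth of $\am$.
\end{claim}
\textit{Proof of Claim~\ref{claim:depth}.} Suppose that a word $w$ leads from $(q,\theta)$ to $(q',\theta')$ in $\am'$, and that $q$ and $q'$ lie in the same component of $\am$. Choose a word $w'$ leading from $q'$ to $q$ in $\am$. Some power $(ww')^j$ with $j\geq1$ acts trivially on the finite set of right cosets of $G_0$. Then $w'(ww')^{j-1}$ leads from $(q',\theta')$ back to $(q,\theta)$. Thus distinct components visited by a path in $\am'$ project to distinct components of $\am$. Cyclic components project into cyclic components, so the depth of $\am'$ is at most that of $\am$.

Now take a path in $\am^\flat$ that visits $k$ cyclic components, and extend it until it reaches a good state. These $k$ components contain no good state, because good states have no outgoing edges in $\am^\flat$. They are also components of $\am'$, because a closed path in $\am'$ through a state of $\am^\flat$ that is not good avoids the good states, and so lies in $\am^\flat$. The final good state lies in a further cyclic component of $\am'$. Hence the depth of $\am'$ is at least $k+1$. \hfill$\blacksquare$

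\begin{claim}\label{claim:cut}
If $u\in L_z$ has the entry word $e$ as a prefix, then $d_Z(\ov{u(t)},\ov{e(t)})\leq M$ for all $t$.
\end{claim}
\textit{Proof of Claim~\ref{claim:cut}.} For $t\leq\ell(e)$ the two prefixes are equal. For larger $t$ we have $e(t)=e$ and $u(t)=ec_q^iw$, where $q$ is the state of $e$ in $\am$ and $\ell(w)<M$. The latter word ends at $z^i\,\ov e\,\ov w$. \hfill$\blacksquare$

\begin{claim}\label{claim:finite}
For all $g\in G$ and $D\geq0$, at most $(n'+1)N\,b(D+n')$ words $u\in L^\flat$ satisfy $d_Z(\ov u,g)\leq D$.
\end{claim}
\textit{Proof of Claim~\ref{claim:finite}.} Each such word is obtained by deleting at most $n'$ letters from an entry word $e$ with $d_Z(\ov e,g)\leq D'$, where $D'=D+n'$. Let $e_1,\dots,e_s$ be distinct entry words with this property, and let $q_i$ be the state of $e_i$ in $\am$. Choose $k_i\in\Z$ with $d(z^{k_i}\ov{e_i},g)\leq D'$, and choose $j$ so that $k_i+j\geq0$ for all $i$. The words $e_ic_{q_i}^{\,k_i+j}$ belong to $L$, and they all end in $B(z^jg,D')$. They are distinct, since their entry words are distinct. By \ref{C1}, $s\leq N\,b(D')$. \hfill$\blacksquare$

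\begin{claim}\label{claim:bounded}
If $u,v\in L^\flat$ and $d_Z(\ov u,\ov v)\leq D$, then for all $t$ we have
\[
d_Z(\ov{u(t)},\ov{v(t)})\leq K(D+2n')+M+2n' .
\]
\end{claim}
\textit{Proof of Claim~\ref{claim:bounded}.} Extend $u$ and $v$ to entry words $e$ and $f$, by at most $n'$ letters each. There is $k\in\Z$ with $d(z^k\ov e,\ov f)\leq D+2n'$. After exchanging $u$ and $v$ if necessary, we may assume that $k\geq0$. Let $q$ be the state of $e$ in $\am$, and put $e^+=ec_q^k$. This word belongs to $L_z$ and ends at $z^k\ov e$. By \ref{C2},
\[
d(\ov{e^+(t)},\ov{f(t)})\leq K(D+2n')\qquad\text{for all }t .
\]
By Claim~\ref{claim:cut}, $d_Z(\ov{e^+(t)},\ov{e(t)})\leq M$. Finally, $d(\ov{e(t)},\ov{u(t)})\leq n'$ and $d(\ov{f(t)},\ov{v(t)})\leq n'$. Since $d_Z\leq d$, the claim follows. \hfill$\blacksquare$

\textbf{Concluding the proof.} As $\varphi$ is a quasi-isometry, Claims~\ref{claim:finite} and~\ref{claim:bounded} give \ref{C1} and \ref{C2} for $\am^\flat$ in $H$. Suppose that $\ov{L_z}$ is $r'$--large. By Claim~\ref{claim:cut}, the $(r'+M)$--neighbourhood of $\ov{L^\flat}$ with respect to $d_Z$ contains $Z\cdot\nn_{r'}(\ov{L_z})$. It therefore contains sets $Z\cdot B(x,R)$ with $R$ arbitrarily large, and these are the balls of $d_Z$. Hence $\varphi(\ov{L^\flat})$ is large in $H$, which is \ref{C3}. Claim~\ref{claim:depth} gives the statement about the depth.
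\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thmi:partial}]
We use induction on the depth of the combing. If the depth is $0$, then $L$ is finite, and so is $G$ by \ref{C3}.

For the inductive step we may assume that $G$ is infinite and, by Lemma~\ref{lem:prune}, that the combing is pruned. Let $z$ be given by Proposition~\ref{prop:direction}. The group $H=C_G(z)/\langle z\rangle$ is amenable, and by Theorem~\ref{thm:quotient} it has a regular partial combing of smaller depth. By induction, $H$ has an abelian subgroup of finite index. Let $G_1$ be the preimage of this subgroup in $C_G(z)$. It has finite index in $G$.

Let $g,h\in G_1$. Then $[g,h]=z^j$ for some $j\in\Z$. Since $z$ is central in $G_1$, we have $[g^k,h^k]=z^{jk^2}$ for all $k\geq1$, and hence
\[
|z^{jk^2}|\leq 2k\,(|g|+|h|).
\]
By Proposition~\ref{prop:direction}\eqref{z:undistorted}, this is possible for all $k$ only if $j=0$. Thus $G_1$ is abelian.
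\end{proof}

Theorem~\ref{thmi:main} follows from Theorem~\ref{thmi:partial} and Lemma~\ref{lem:automatic}. Corollary~\ref{cori:soluble} is a special case of it.

\begin{proof}[Proof of Corollary~\ref{cori:decidable}]
From the given structure one can compute an automaton for a language $L_0$ as in Lemma~\ref{lem:automatic}, by \cite[Theorem~2.5.1]{ECHLPT}. Applying Lemma~\ref{lem:length} along a geodesic from $1$ to $\ov u$, we find a constant $C$ such that $|\ov u|\leq\ell(u)\leq C(|\ov u|+1)$ for all $u\in L_0$. Hence $L_0$ has polynomial growth if and only if $G$ does. Groups of polynomial growth are amenable, and by Theorem~\ref{thmi:main} amenable automatic groups have polynomial growth. So $G$ is amenable exactly when $L_0$ has polynomial growth. In the automaton of Lemma~\ref{lem:automatic}, this happens exactly when each cyclic component is a single cycle, a condition that can be checked.
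\end{proof}

\appendix

\section{Asynchronous combings}\label{sec:async}

In this appendix we prove Theorem~\ref{thmi:async}. Two infinite cyclic subgroups are \emph{commensurable} if their intersection is non-trivial. This is an equivalence relation, and $G$ acts on the set of classes by conjugation. The \emph{commensurator} of an infinite cyclic subgroup is the stabiliser of its class.

We use the following fact from \cite[Sections~7.2 and~7.3]{ECHLPT}. An asynchronously automatic group $G$ has a regular language mapping bijectively onto $G$, such that two words ending at distance at most $1$ trace paths at uniformly bounded Hausdorff distance.

Let $G$ be infinite and asynchronously automatic. The proofs of Lemmas~\ref{lem:automatic} and~\ref{lem:prune} give an automaton in which every state has an outgoing edge, and whose language $L$ satisfies \ref{C1}, \ref{C3} and the following replacement for \ref{C2}.
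\begin{itemize}
\item[(A)] There is $K$ such that any two words of $L$ ending at distance at most $2r+1$ trace paths at Hausdorff distance at most $K$.
\end{itemize}
Lemmas~\ref{lem:direction}, \ref{lem:tail} and~\ref{lem:folner} do not use \ref{C2}, so they still apply. We take directions with respect to $M=n!$, and we put $P=n^2b(K)$.

There is a number $F$ such that every subword $w$ of a word of $L$ with $|\ov w|\leq P+K+2r+1$ has length at most $F$. Indeed, fix for each state $q$ a word $w_q\in L$ with state $q$. If $w$ can be read from $q$, then $w_qw$ belongs to $L$ and ends in a fixed ball, so \ref{C1} leaves finitely many possibilities for $w$. We now put $m=n+P+F$.

\begin{lemma}[Neighbouring lines are commensurable]\label{lem:async}
Let $B(x,R)$ be unbranched, with $R\geq m$. If $u,v\in L$ end in $B(x,R-m)$ and $d(\ov u,\ov v)\leq2r+1$, then $u$ and $v$ are terminal, and $\langle\tau(u)\rangle$ and $\langle\tau(v)\rangle$ are commensurable.
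\end{lemma}
\begin{proof}
For each integer $t\in[\ell(u)-P,\ell(u)]$, use (A) to choose $s\leq\ell(v)$ with $d(\ov{u(t)},\ov{v(s)})\leq K$. Then $d(\ov{v(s)},\ov v)\leq P+K+2r+1$, so $s\geq\ell(v)-F$. By Lemma~\ref{lem:tail}, both $u(t)$ and $v(s)$ are terminal.

By the pigeonhole principle, there are two such pairs $(t,s)$ and $(t',s')$, with $t<t'$, that give the same two states and the same difference $\ov{u(t)}^{\,-1}\ov{v(s)}$. Hence
\[
g:=\ov{u(t')}\;\ov{u(t)}^{\,-1}=\ov{v(s')}\;\ov{v(s)}^{\,-1}.
\]
Write $u(t')=u(t)\alpha$, and let $q$ be the state of $u(t)$. Then $\alpha^M=c_q^{\,t'-t}$, since both words can be read from $q$ and they have the same length. So $g^M=\tau(u)^{t'-t}$, which is non-trivial. The same argument gives $g^M=\tau(v)^{s'-s}$, where we apply it to $g^{-1}$ if $s'<s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmi:async}]
Define $\zz$ by \eqref{eq:Z}. By Lemma~\ref{lem:folner}, there is an unbranched ball $B(x,m+r+|\zz|)$. For $y\in B(x,|\zz|)$ choose $u_y\in L$ with $d(\ov{u_y},y)\leq r$, and put $z=\tau(u_x)$. Sliding the endpoint and using Lemma~\ref{lem:async}, we see that every $\langle\tau(u_y)\rangle$ is commensurable with $\langle z\rangle$. Since $y^{-1}\tau(u_y)y\in\zz$, the subgroups $y^{-1}\langle z\rangle y$ with $y\in B(x,|\zz|)$ fall into at most $|\zz|$ commensurability classes.

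As in the proof of Theorem~\ref{thm:global}, the set of classes obtained from $B(x,j)$ equals the one obtained from $B(x,j+1)$ for some $j<|\zz|$. This set is then invariant under $G$. So the class of $\langle z\rangle$ has finite orbit, and its stabiliser has finite index.
\end{proof}

\begin{example}
An infinite simple amenable group $G$ is never asynchronously automatic. Otherwise, as $G$ has no proper subgroup of finite index, it would commensurate an infinite cyclic subgroup $\langle z\rangle$. Sending $g$ to $j/i$ whenever $gz^ig^{-1}=z^j$ with $i\neq0$ defines a homomorphism $G\to\Q^\times$, which must be trivial. Then a non-trivial power of $z$ commutes with all the generators, which is absurd.
\end{example}

\begin{example}
In a group $\Z^2\rtimes\Z$ with hyperbolic monodromy, no infinite cyclic subgroup has a commensurator of finite index. Theorem~\ref{thmi:async} therefore recovers Brady's theorem \cite{Brady} that these groups are not asynchronously automatic.
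\end{example}

\end{document}
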